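# The second-order term of the average specification number of threshold functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Anthony proved that the average specification number of a Boolean threshold function of $n$ variables satisfies $n+1\le\bar\sigma_n\le 2n$. Xie then proved that $2n-\bar\sigma_n$ decays faster than every power of $n$. We determine this difference asymptotically:
$$2n-\bar\sigma_n\sim \tfrac14 n^3(3/4)^n .$$
We also show that it has a full asymptotic expansion down to the scale $2^{-n}$. The proof gives the second-order terms for the number of threshold functions and for the number of chambers of the resonance arrangement. It also proves the Kalai–Linial–Odlyzko conjecture on spans of random sign vectors in its sharp form.

## 1. Introduction

A threshold function on $\{0,1\}^n$ is the indicator of a halfspace. Its *specification number* is the least number of labelled points that distinguish it from every other threshold function. Let $T_n$ be the number of threshold functions and $\bar\sigma_n$ their average specification number. Let $R_n$ be the number of chambers of the resonance arrangement $\{x^\perp: 0\ne x\in\{0,1\}^n\}$.

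### Previous results

Anthony [1, Theorem 6.1 and Corollary 5.3] proved
$$n+1\le\bar\sigma_n\le 2n,\qquad \bar\sigma_n=\frac{2^{n+1}R_n}{T_n}. \tag{1}$$
The upper bound comes from a theorem of Fukuda, Tamura and Tokuyama [3]. Anthony asked whether $\bar\sigma_n/(n+1)$ converges.

Xie [15] answered this question and obtained the best previous estimates: for every fixed $K$,
$$2n-O_K(n^{-K})\le\bar\sigma_n\le 2n,\qquad T_n=2\binom{2^n-1}{n}\bigl(1+O_K(n^{-K})\bigr).$$

These estimates depend on the probability that the span of $r$ random vectors in $\{\pm1\}^d$ contains a sign vector other than those vectors and their negatives. The Kalai–Linial–Odlyzko conjecture, as stated in [15, §1.3], says that this probability is asymptotic to $4\binom r3(3/4)^d$ for all $r\le d-1$. Odlyzko [9] proved this for $r\le d-10d/\log d$, and Kahn, Komlós and Szemerédi [7] proved it for $r\le d-C$. At $r=d-1$, the case needed here, Xie proved the upper bound $O_K(d^{-K})$.

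Irmatov had earlier claimed both the conjecture and the leading asymptotics of $T_n$. Xie [15, §§1.1, 1.3] reports unresolved issues in those arguments, and we do not rely on them.

### New results

**Theorem 1.** (a) As $n\to\infty$,
$$\bar\sigma_n=2n-\frac{n(n-1)(n-2)}{4}\Bigl(\frac34\Bigr)^n+O\Bigl(n^6\bigl(\tfrac58\bigr)^n\Bigr), \tag{2}$$
$$T_n=2\binom{2^n-1}{n}\left[1-\frac34\binom n3\Bigl(\frac34\Bigr)^n+O\Bigl(n^5\bigl(\tfrac58\bigr)^n\Bigr)\right], \tag{3}$$
$$R_n=2\binom{2^n-2}{n-1}\left[1-\left(\frac34\binom n3+\frac14\binom{n-1}2\right)\Bigl(\frac34\Bigr)^n+O\Bigl(n^5\bigl(\tfrac58\bigr)^n\Bigr)\right]. \tag{4}$$

(b) For every $\lambda>1/2$ there are finitely many rationals $\lambda_i\in(\frac12,\frac34]$ and polynomials $P_i$ with rational coefficients such that
$$\bar\sigma_n=2n-\sum_iP_i(n)\lambda_i^n+O(\lambda^n).$$

Thus both the lower and the upper bound on $\bar\sigma_n$ are improved, and they now agree to second order. Formula (3) also shows that the relative error $O(n^22^{-n})$ claimed in [5] cannot hold.

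**Theorem 2 (Kalai–Linial–Odlyzko conjecture).** Let $X_1,\dots,X_r$ be independent and uniform in $\{\pm1\}^d$. Uniformly for $3\le r\le d-1$, the probability that their span contains a sign vector other than $\pm X_1,\dots,\pm X_r$ is
$$4\binom r3\Bigl(\frac34\Bigr)^d+O\Bigl(r^5\bigl(\tfrac58\bigr)^d\Bigr).$$

Both theorems rest on the following estimate.

**Theorem 3.** Fix $\alpha\in(0,1)$, and let $A$ be a uniformly random $(n-1)\times n$ matrix with entries in $\{0,1\}$. With probability at least $1-2^{-n+o(n)}$, the rows of $A$ are linearly independent and no linear combination of them with at least $\alpha n$ nonzero coefficients lies in $\{0,1\}^n$.

### Method

A further cube point in the row space of $A$ completes $A$ to a singular square matrix. An event of probability $(3/4)^n$ for $A$ can then correspond to singular matrices of total probability only about $(3/8)^n$. This is far below the singularity probability determined in [14, 4].

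We start from an idea of Xie [15]. The coefficient of the extra point in the primitive integer relation divides all maximal minors of $A$, and the extra point can be exchanged with a row.

The new step is an exponentially sharp bound for the resulting congruences (Proposition 6). Its main input is Proposition 4, which shows, using the reverse Minkowski theorem, that lattices of very large index containing the columns of a random matrix have few cube points. Two further techniques are adapted from earlier work: the swapping argument of [7, 13], and the device of Nguyen and Wood [8] of considering only primes that divide an already exposed minor.

## 2. Notation and quoted results

Write $Q_m=\{0,1\}^m$. A *random matrix* has independent uniform entries in $\{0,1\}$. Logarithms are natural. For $S\subseteq\mathbb R^m$ and $w\in\mathbb R^m$, put
$$\mu(S)=2^{-m}|S\cap Q_m|,\qquad \rho(w)=\max_t\mu\{x:\langle w,x\rangle=t\}.$$
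Let $\mathrm{Comp}_n(\delta)$ be the set of unit vectors in $\mathbb R^n$ within distance $\delta$ of a vector with at most $\delta n$ nonzero coordinates. The determinant of a lattice is its covolume in its linear span, and $\det\{0\}=1$. An integer vector is *primitive* if its coordinates have greatest common divisor 1. Dimensions are always large in terms of the fixed parameters.

We use the following results.

**(Q1)** (Tikhomirov [14, Theorem A].) A random $n\times n$ matrix is singular with probability $2^{-n+o(n)}$.

**(Q2)** ([14, Proposition 3.6].) For every $\varepsilon\in(0,1)$ there are $\gamma,\delta\in(0,1)$ such that a random $(n-1)\times n$ matrix $A$ satisfies
$$\mathbb P\bigl(\|Ax\|_2\le\gamma\sqrt n\text{ for some }x\in\mathrm{Comp}_n(\delta)\bigr)\le2^{-(1-\varepsilon)n}.$$

**(Q3)** (Jain, Sah and Sawhney [6, Proposition 2.7], with $k=1$; implicit in [14].) Fix $\delta,\varepsilon\in(0,1)$. With probability at most $4^{-n}$, a random $(n-1)\times n$ matrix has rank $n-1$ and a unit kernel vector $v\notin\mathrm{Comp}_n(\delta)$ with $\rho(v)>2^{-(1-\varepsilon)n}$.

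The source states this in terms of a threshold function. Its conclusion gives $\rho(v)\le 2L(1/2+\varepsilon')^n$, where $\varepsilon'>0$ is arbitrary and $L$ is independent of $n$. This implies the form above.

**(Q4)** (Reverse Minkowski theorem; Regev and Stephens-Davidowitz [10, Theorem 1.2].) If every sublattice of a lattice $L\subset\mathbb R^k$ has determinant at least 1, then
$$\sum_{y\in L}e^{-\pi t^2\|y\|_2^2}\le\frac32,\qquad t=10(\log k+2).$$

**(Q5)** (Hanson–Wright inequality; see [11].) If $\Pi$ is an $s\times s$ matrix of operator norm at most 1 and $\xi$ is uniform in $\{\pm1\}^s$, then, for an absolute constant $c>0$,
$$\mathbb P\bigl(|\xi^{\mathsf T}\Pi\xi-\operatorname{tr}\Pi|\ge t\bigr)\le2e^{-c\min(t^2/s,\;t)}.$$

**(Q6)** (Erdős [2].) If $c_1,\dots,c_s$ are nonzero reals and $\xi$ is uniform in $\{\pm1\}^s$, then $\mathbb P(\sum c_i\xi_i=0)\le2^{-s}\binom s{\lfloor s/2\rfloor}$.

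We also use Hadamard's inequality, and the fact that a $k$-dimensional subspace contains at most $2^k$ points of $\{0,1\}^m$ or of $\{\pm1\}^m$. The latter holds because some $k$ coordinates determine a point of the subspace.

## 3. Lattices of large index

Fix $\varepsilon,\eta\in(0,1)$. Call a lattice $\Lambda\subseteq\mathbb Z^m$ *$(\varepsilon,\eta)$-rich* if

- $\mathbb Z^m/\Lambda$ is finite and cyclic, of order at least $m^{\eta m}$;
- $\Lambda\cap Q_m$ spans $\mathbb R^m$ and has at least $2^{\varepsilon m}$ elements.

**Proposition 4.** There is $c=c(\varepsilon,\eta)>0$ such that the following event has probability at most $e^{-cm^2}$: a random $m\times m$ matrix is nonsingular and some $(\varepsilon,\eta)$-rich lattice contains all its columns.

**Proof.** Steps 1 and 2 are deterministic. They concern a fixed rich lattice $\Lambda$, and all estimates are uniform in $\Lambda$.

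*Step 1: many cube points of $\Lambda$ lie in an affine subspace of large codimension.*

Put $b=m^{\eta/2}$. Among the sublattices of $\Lambda$ of all ranks, choose $\Lambda_0$ minimising $\det\Lambda_0/b^{\operatorname{rank}\Lambda_0}$. The minimum exists because squared determinants are positive integers. Let $W$ be the span of $\Lambda_0$. Minimality gives $\Lambda_0=\Lambda\cap W$, and comparison with $\{0\}$ gives $\det\Lambda_0\le b^m$.

Let $L$ be the orthogonal projection of $\Lambda$ onto $W^\perp$. It is a lattice of rank $k=\dim W^\perp$. The preimage in $\Lambda$ of a sublattice $L'\subseteq L$ has determinant $\det\Lambda_0\cdot\det L'$. Minimality therefore gives
$$\det L'\ge b^{\operatorname{rank}L'}. \tag{5}$$

The projections of the points of $\Lambda\cap Q_m$ span $W^\perp$ and have length at most $\sqrt m$. Hence $\det L\le m^{k/2}$, and
$$m^{\eta m}\le\det\Lambda=\det\Lambda_0\cdot\det L\le m^{\eta m/2+k/2}.$$
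Thus $k\ge\eta m$.

By (5), we may apply (Q4) to $b^{-1}L$. It shows that $L$ has at most $\exp(O(m^{1-\eta}\log^2m))=e^{o(m)}$ points of length at most $\sqrt m$. So some translate of $W$ contains a set $S\subseteq\Lambda\cap Q_m$ with
$$|S|\ge e^{-o(m)}|\Lambda\cap Q_m|.$$

*Step 2: $\Lambda$ is exponentially denser on some face of the cube.*

Put $s=\lfloor\varepsilon m/2\rfloor$. We claim that there is a face $F\subset Q_m$, obtained by fixing $s$ coordinates, such that
$$\frac{|\Lambda\cap F|}{|F|}\ge e^{c_1m}\mu(\Lambda),\qquad|\Lambda\cap F|\ge2^s, \tag{6}$$
where $c_1=c_1(\varepsilon,\eta)>0$.

The set of sign vectors $S'=\{2x-\mathbf 1:x\in S\}$ spans a subspace of codimension at least $k-1$. Let $\Pi$ be the orthogonal projection onto its orthogonal complement. For $\xi\in S'$ we have $\xi^{\mathsf T}\Pi\xi=0$, so
$$\sum_{i\ne j}\Pi_{ij}\xi_i\xi_j=-\operatorname{tr}\Pi\le-(\eta m-1).$$

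For an $s$-subset $J\subset[m]$, let $\Pi_J$ be the corresponding principal submatrix, and put
$$f_J(\xi)=\sum_{i\ne j\in J}\Pi_{ij}\xi_i\xi_j=\xi_J^{\mathsf T}\Pi_J\xi_J-\operatorname{tr}\Pi_J\ge-m.$$
Set $\kappa=\eta\varepsilon^2/10$. For each $\xi\in S'$, the average of $f_J(\xi)$ over $J$ is at most
$$-(\eta m-1)\frac{s(s-1)}{m(m-1)}\le-2\kappa m.$$
Fix $J$ for which the average of $f_J$ over $S'$ is at most $-2\kappa m$. Since $f_J\ge-m$, at least $\kappa|S|$ points of $S'$ have $f_J\le-\kappa m$.

By (Q5), at most $2^{s+1}e^{-c_2m}$ patterns $\xi_J$ satisfy this inequality, for some $c_2=c_2(\kappa)>0$. One pattern is therefore shared by at least
$$\kappa|S|\,2^{-s-1}e^{c_2m}\ge e^{c_2m/2}\,2^{-s}|\Lambda\cap Q_m|$$
points. The corresponding face satisfies (6) with $c_1=c_2/2$, because $|\Lambda\cap Q_m|\ge2^{2s}$.

*Step 3: swapping.*

Assign one such face to every rich lattice, and fix a face $F$. Let $X_1,\dots,X_m$ be the columns of the random matrix. Let $Y_1,\dots,Y_s$ be independent uniform points of $F$, independent of the $X_i$.

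For $\Lambda$ assigned to $F$, let $x_\Lambda,y_\Lambda,z_\Lambda$ be the probabilities that the respective lists
$$(X_1,\dots,X_m),\qquad(Y_1,\dots,Y_s),\qquad(Y_1,\dots,Y_s,X_{s+1},\dots,X_m)$$
are linearly independent and contained in $\Lambda$.

A subspace of dimension less than $s$ contains at most half of $\Lambda\cap F$. So (6) gives
$$y_\Lambda\ge\bigl(e^{c_1m}\mu(\Lambda)/2\bigr)^s.$$
If the first two events both occur, some $m-s$ of the $X_i$ complete the $Y_i$ to a basis of $\mathbb R^m$, and the other $s$ of the $X_i$ lie in $\Lambda$. Hence
$$x_\Lambda y_\Lambda\le\binom ms\mu(\Lambda)^sz_\Lambda,\qquad\text{so}\qquad x_\Lambda\le2^m(2e^{-c_1m})^sz_\Lambda.$$

Any $m$ linearly independent points of $Q_m$ generate a lattice $\Lambda'$ of index at most $m^{m/2}$. If $\Lambda\supseteq\Lambda'$ and $\mathbb Z^m/\Lambda$ is cyclic, then $\Lambda/\Lambda'$ is the kernel of a character of $\mathbb Z^m/\Lambda'$. There are thus at most $m^{m/2}$ such $\Lambda$, and so $\sum_\Lambda z_\Lambda\le m^{m/2}$.

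Summing over the at most $3^m$ faces bounds the required probability by
$$6^m\,m^{m/2}\,(2e^{-c_1m})^s\le e^{-cm^2}.\qquad\square$$

## 4. Congruences between the rows

In this section and the next, $m=n-1$ and $A$ is a random $m\times n$ matrix. When $A$ has rank $m$, let $v\in\mathbb Z^n$ be a primitive vector spanning its kernel.

**Lemma 5.** Let $z=\lceil3n/\log n\rceil$. With probability at least $1-2^{-n+o(n)}$, the matrix $A$ has rank $m$ and every prime power greater than $\sqrt n$ divides fewer than $z$ coordinates of $v$.

**Proof.** We first prove a general bound. Fix $J\subset[n]$ of size $t$, where $1\le t\le m$. Fix $\beta\in(0,1)$, and for each prime $p$ fix a power $r_p>1$ of $p$. Let $\mathcal E_J$ be the event that $A$ has rank $m$ and

1. for every prime $p$, $\;\mu\{x\in\mathbb Z^n:\langle v,x\rangle\equiv0\pmod{r_p}\}\le\beta$;
2. for some prime $p$, $\;r_p\mid v_j$ for all $j\notin J$.

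We claim that
$$\mathbb P(\mathcal E_J)\le\binom mt\,n^2\,\beta^{m-t}. \tag{7}$$

Suppose $\mathcal E_J$ occurs, and let $A_J$ consist of the columns indexed by $J$. If $A_J$ has rank less than $t$, then $v$ vanishes outside $J$, and we take $p=2$ in condition 2. Otherwise take any $p$ satisfying condition 2. In both cases $A_Jv_J\equiv0\pmod{r_p}$ and $v_J\not\equiv0\pmod p$.

Over the local ring $\mathbb Z_{(p)}$, the rows of $A_J$ generate a free module of rank at most $t$. By Nakayama's lemma, some set $I$ of $t$ rows generates this module. If $A_J$ has rank $t$, then $\det A_{I,J}$ is a nonzero multiple of $p$. So $p$ belongs to a list of at most $n^2$ primes determined by $A_{I,J}$: the prime 2, together with the prime factors of $\det A_{I,J}$ if this is nonzero.

Now fix $I$ and condition on $A_{I,J}$. For each $p$ on the list choose, if possible, a vector $v'\in\mathbb Z^J$, depending only on $A_{I,J}$ and $p$, with
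$$A_{I,J}v'\equiv0\pmod{r_p},\qquad\mu\{x\in\mathbb Z^J:\langle v',x\rangle\equiv0\pmod{r_p}\}\le\beta.$$
For the pair $(I,p)$ found above, $v_J$ shows that such a choice exists. The generating property then forces the other $m-t$ rows of $A_J$ to annihilate $v'$ modulo $r_p$. For fixed $(I,p)$ this has conditional probability at most $\beta^{m-t}$. A union bound proves (7).

Apply (7) first with $r_p=p$, $\beta=1/2$ and $t=t_0:=\lfloor n^{4/5}\rfloor$. Condition 1 is automatic because $v$ is primitive. Sum over $J$ and use (Q1). Outside an event of probability at most $2^{-n+o(n)}$, the matrix $A$ has rank $m$ and, for every prime $p$, at least $t_0$ coordinates of $v$ are coprime to $p$.

When this holds, Fourier inversion and Hölder's inequality give, for every prime power $r>\sqrt n$,
$$\mu\{x:\langle v,x\rangle\equiv0\ (\mathrm{mod}\ r)\}\le\frac1r\sum_{k=0}^{r-1}\prod_j\Bigl|\cos\frac{\pi kv_j}r\Bigr|\le\frac1r\sum_{k=0}^{r-1}\Bigl|\cos\frac{\pi k}r\Bigr|^{t_0}\le\frac1r+O(t_0^{-1/2})\le n^{-1/3}.$$

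Apply (7) again, with $r_p$ the least power of $p$ exceeding $\sqrt n$, $\beta=n^{-1/3}$ and $t=n-z$. The remaining failure probability is at most
$$\binom nz\binom m{z-1}n^2\,n^{-(z-1)/3}=e^{-n+o(n)}.\qquad\square$$

**Proposition 6.** Fix $\varepsilon\in(0,1/10)$ and put $\tau=2^{-(1-\varepsilon)n}$. Let $\mathcal D$ be the set of $m\times n$ zero-one matrices $A$ of rank $m$ for which there are $w\in\mathbb Z^m$ and an integer $h\ge1$ with
$$w^{\mathsf T}A\equiv0\pmod h,\qquad\gcd(h,w_1,\dots,w_m)=1,\qquad\|w\|_\infty\le h,\qquad\rho(w)\le2\tau.$$
Then $\mathbb P(A\in\mathcal D)\le2^{-(1-5\varepsilon)n}$.

**Proof.** We show that some column of $A$ lies in a lattice of small measure, taken from a short list determined by the other columns.

Fix $\eta\in(0,\varepsilon/20)$ so small that $\sum_{i\le4\eta n}\binom ni\le2^{\varepsilon n/2}$. Put $H=n^{\eta n}$. Call a positive integer *admissible* if it is prime or at most $H^2$.

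An integer $1\le D\le n^{n/2}$ has at most $2^{\varepsilon n}$ admissible divisors. Indeed, counted with multiplicity, $D$ has at most $n$ prime factors exceeding $\sqrt n$, and a divisor that is at most $H^2$ uses at most $4\eta n$ of them. The exponents of the primes up to $\sqrt n$ can be chosen in at most $(n^2)^{\sqrt n}$ ways. Finally, $D$ has at most $n^2$ prime divisors.

By Lemma 5 and Proposition 4, we may discard an event of probability at most $2^{-n+o(n)}$ and assume two things. First, the conclusion of Lemma 5 holds. Second, no nonsingular $m\times m$ submatrix of $A$ has all its columns in an $(\varepsilon,\eta/2)$-rich lattice. Suppose that $A\in\mathcal D$, with witnesses $w$ and $h$.

*Choice of a modulus.* If $h\le H$, let $q=h$. Otherwise let $q$ be the least divisor of $h$ exceeding $H$. In the second case $q$ is either prime or a product of two proper divisors, each at most $H$. So $q$ is always admissible.

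*Choice of a column.* We claim that there is an index $j$ with
$$v_j\ne0,\qquad g:=\gcd(q,v_j)\le2^{\varepsilon n}. \tag{8}$$
If $q$ is prime, this follows from primitivity of $v$. Otherwise $q\le H^2$. Summing over the prime powers dividing $q$ and using Lemma 5,
$$\frac1n\sum_j\log\gcd(q,v_j)=\sum_{p^a\mid q}\frac{\#\{j:p^a\mid v_j\}}n\log p\le\sqrt n\log n+\frac zn\log q\le(6\eta+o(1))n.$$
Fewer than $z=o(n)$ coordinates of $v$ vanish. So some $j$ with $v_j\ne0$ has $\log\gcd(q,v_j)\le7\eta n$, which gives (8).

*The lattice.* Let $a$ be column $j$ of $A$, and let $B$ be the matrix of the other columns. Since $v_j\ne0$, the matrix $B$ is nonsingular. The map $x\mapsto\langle w,x\rangle\bmod q$ is onto $\mathbb Z/q\mathbb Z$ and vanishes on $B\mathbb Z^m$. Hence $q\mid\det B$. Define
$$\Gamma(B,q,g)=\{x\in\mathbb Z^m:gx\in B\mathbb Z^m+q\mathbb Z^m\}.$$
We have $v_ja\in B\mathbb Z^m$ and $qa\in q\mathbb Z^m$. Bézout's identity therefore gives $a\in\Gamma(B,q,g)$. Moreover,
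$$\Gamma(B,q,g)\subseteq\Lambda:=\{x\in\mathbb Z^m:\langle w,x\rangle\equiv0\pmod{q/g}\}.$$

If $h\le H$, then $q=h$ and $|\langle w,x\rangle|\le mh$ on $Q_m$. At most $2mg+1$ multiples of $h/g$ lie in this range, so $\mu(\Lambda)\le(2mg+1)\cdot2\tau$.

If $h>H$, then $\mathbb Z^m/\Lambda$ is cyclic of order $q/g\ge H2^{-\varepsilon n}\ge m^{\eta m/2}$. The lattice $\Lambda$ contains the columns of $B$, so it is not $(\varepsilon,\eta/2)$-rich. Therefore $\mu(\Lambda)<2^{-(1-\varepsilon)m}\le2\tau$.

In both cases,
$$\mu(\Gamma(B,q,g))\le4n\,2^{\varepsilon n}\tau. \tag{9}$$

*The union bound.* Fix $j$ and condition on a nonsingular $B$. There are at most $2^{\varepsilon n}$ admissible divisors $q$ of $\det B$, and at most $2^{\varepsilon n}$ values of $g$. The lattice $\Gamma(B,q,g)$ depends only on these data, while $a$ is still uniform on $Q_m$. Summing over $j$ and over the pairs $(q,g)$ that satisfy (9), we get
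$$\mathbb P(A\in\mathcal D)\le2^{-n+o(n)}+4n^22^{3\varepsilon n}\tau\le2^{-(1-5\varepsilon)n}.\qquad\square$$

## 5. Proof of Theorem 3

Fix $\varepsilon\in(0,1/10)$, put $\tau=2^{-(1-\varepsilon)n}$, and take $\gamma,\delta$ from (Q2). By (Q1)–(Q3), with probability at least $1-3\tau$ the matrix $A$ has rank $m$ and $\rho(v)\le\tau$. Its row space $v^\perp$ then contains at most $2^{\varepsilon n}$ points of $Q_n$.

Let $\mathcal M$ be the set of $n\times n$ zero-one matrices $M$ of rank $n-1$ such that

- the row space of $M$ contains at most $2^{\varepsilon n}$ points of $Q_n$;
- the primitive integer vector $u$ with $u^{\mathsf T}M=0$, which is unique up to sign, has at least $\alpha n$ nonzero coordinates.

If a matrix $A$ as in the first paragraph violates the theorem, appending the offending combination as a last row gives a member of $\mathcal M$. The failure probability is therefore at most $3\tau+2^{-mn}|\mathcal M|$.

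Write $M_{-i}$ and $u_{-i}$ for the results of deleting row $i$ and coordinate $i$. If $u_i\ne0$, then $M_{-i}$ and $M$ have the same row space. So, for every set $\mathcal S$ of $m\times n$ zero-one matrices,
$$\#\{M\in\mathcal M:M_{-i}\in\mathcal S\text{ for some }i\text{ with }u_i\ne0\}\le n2^{\varepsilon n}|\mathcal S|. \tag{10}$$
Put $\hat u=u/\|u\|_2$. The following three cases cover $\mathcal M$.

*Case 1: $\hat u\in\mathrm{Comp}_n(\delta/4)$.* Choose $i$ with $0<|\hat u_i|\le(\alpha n)^{-1/2}$. Then $\|\hat u_{-i}\|_2\ge1/2$, so $x=\hat u_{-i}/\|\hat u_{-i}\|_2$ lies in $\mathrm{Comp}_m(\delta)$. Also
$$\|M_{-i}^{\mathsf T}x\|_2\le2|\hat u_i|\sqrt n\le2\alpha^{-1/2}\le\gamma\sqrt m.$$
Apply (Q2) in dimension $m$ to the first $m-1$ rows of the transpose. It shows that at most $2\tau\cdot2^{mn}$ matrices of size $m\times n$ admit such a vector $x$. By (10), this case contains at most $2n2^{\varepsilon n}\tau\cdot2^{mn}$ matrices.

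*Case 2: $\hat u\notin\mathrm{Comp}_n(\delta/4)$ and $\rho(u)>\tau$.* Some $n-1$ columns of $M$ are linearly independent, and $u$ spans the kernel of their transpose. By (Q3), this case contains at most $n4^{-n}2^{n^2}=n2^{-n}\cdot2^{mn}$ matrices.

*Case 3: $\rho(u)\le\tau$.* Choose $i$ with $|u_i|=\|u\|_\infty$, and put $h=|u_i|$ and $w=u_{-i}$. Restricting to $x_i=0$ shows that $\rho(w)\le2\rho(u)$. Thus $w$ and $h$ witness that $M_{-i}\in\mathcal D$. By (10) and Proposition 6, this case contains at most $n2^{-(1-6\varepsilon)n}\cdot2^{mn}$ matrices.

The failure probability is therefore at most $2^{-(1-7\varepsilon)n}$ for large $n$. Since $\varepsilon$ was arbitrary, Theorem 3 follows. $\square$

## 6. Short relations and the proof of Theorem 2

The treatment of short relations follows Odlyzko [9]. Let $X_1,\dots,X_r$ be independent and uniform in $\{\pm1\}^d$, with $3\le r\le d-1$. For $I\subseteq[r]$ with $|I|\ge2$, let $\mathcal C_I$ be the event that $(X_i)_{i\in I}$ are linearly independent and some combination $\sum_{i\in I}c_iX_i$, with all $c_i\ne0$, is a sign vector.

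**Lemma 7.**

(i) With probability at least $1-2^{-d+o(d)}$, the $X_i$ are linearly independent and no $\mathcal C_I$ with $|I|\ge8$ occurs.

(ii) $\sum_{4\le|I|\le7}\mathbb P(\mathcal C_I)=O(r^5(5/8)^d)$.

(iii) If $|I|=2$, then $\mathcal C_I$ is empty. If $|I|=3$, then $\mathbb P(\mathcal C_I)=4(3/4)^d+O(2^{-d})$, and on $\mathcal C_I$ the span of the three vectors contains exactly one further pair of opposite sign vectors.

(iv) The sum of $\mathbb P(\mathcal C_I\cap\mathcal C_J)$ over distinct triples $I,J$ is $O(r^4(5/8)^d)$.

**Proof.** Let $|I|=s$. For fixed nonzero $c_i$ and independent uniform signs $\xi_i$, applying (Q6) with an additional coefficient 1 gives
$$\mathbb P\Bigl(\sum_{i\in I}c_i\xi_i=\pm1\Bigr)\le\beta_s:=2^{-s}\binom{s+1}{\lfloor(s+1)/2\rfloor}.$$
The sequence $\beta_s$ is nonincreasing, with
$$\beta_3=\tfrac34,\qquad\beta_4=\beta_5=\tfrac58,\qquad\beta_6=\beta_7=\tfrac{35}{64},\qquad\beta_8=\tfrac{63}{128}<\tfrac12.$$

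On $\mathcal C_I$, restriction to a suitable set of $s$ coordinates shows that
$$(c_i)_{i\in I}=B^{-1}y\quad\text{for a nonsingular $s\times s$ sign matrix $B$ and some }y\in\{\pm1\}^s. \tag{11}$$
A union bound over $B$ and $y$ gives $\mathbb P(\mathcal C_I)\le2^{s^2+s}\beta_s^d$. This proves (ii).

Alternatively, choose the $s$ coordinates and $y$, and condition on the entries of the $X_i$ in those coordinates. This gives $\mathbb P(\mathcal C_I)\le\binom ds2^s\beta_s^{d-s}$. For a small absolute constant $\alpha>0$, the sets with $8\le|I|\le\alpha d$ therefore contribute at most
$$\sum_{s\le\alpha d}\binom ds^22^s(63/128)^{d-s}=O(2^{-d}).$$

For larger sets, put $n=d-1$ and extend the list to $X_1,\dots,X_n$. Change signs of vectors so that all first coordinates equal 1. Then change signs of coordinates so that $X_n=\mathbf 1$. Now $X_i=\mathbf 1-2(0,a_i)$ for $i<n$, where the $a_i$ are independent and uniform in $Q_n$. The $X_i$ are linearly independent exactly when the $a_i$ are.

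A sign vector $\sum c_iX_i$ with first coordinate 1 equals $\mathbf 1-2(0,y)$, where $y=\sum_{i<n}c_ia_i\in Q_n$. If more than $\alpha d$ of the $c_i$ are nonzero, this last combination has at least $\alpha n/2$ nonzero coefficients. Theorem 3 completes the proof of (i).

For (iii), view each coordinate of $(X_i)_{i\in I}$ as a pattern in $\{\pm1\}^I$, taken up to sign. If all patterns occur and $\mathcal C_I$ holds, then $(\sum c_i\xi_i)^2=1$ on the whole cube. This forces $c_ic_j=0$ for $i\ne j$, a contradiction. For $|I|=2$, linear independence requires both patterns, so $\mathcal C_I$ is empty.

For $|I|=3$ there are four patterns, and linear independence holds exactly when at least three occur. Suppose exactly one is missing. After changing signs of vectors, it is the constant pattern. The sum of the three vectors is then a sign vector. The span contains at most eight sign vectors, so this sum and its negative are the only further ones. Thus $\mathcal C_I$ is the event that exactly one pattern is missing, which has probability $4(3/4)^d+O(2^{-d})$.

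For (iv), fix the two missing patterns. If $|I\cap J|\le1$, a coordinate avoids both with probability $9/16$. If $|I\cap J|=2$, it does so with probability at most $1-\frac14-\frac14+\frac18=\frac58$. The sum is therefore $O(r^6(9/16)^d+r^4(5/8)^d)$, which gives (iv). $\square$

For linearly independent $X_i$, a further sign vector lies in the span exactly when some $\mathcal C_I$ occurs. Theorem 2 follows from Lemma 7 and the first two Bonferroni inequalities. $\square$

## 7. Proof of Theorem 1

### Broken circuits

Let $N=2^n$ and $E=\{1\}\times\{\pm1\}^n$. Then $T_n$ is the number of chambers of the arrangement $\{e^\perp:e\in E\}$, and $R_n$ is the number of chambers of its restriction to any one of its hyperplanes [1, Corollary 5.3].

Fix a linear order on $E$. A *broken circuit* is a minimal linearly dependent set with its first element removed. A set is *NBC* if it contains no broken circuit. NBC sets are linearly independent. By the theorems of Whitney and Zaslavsky, the number of chambers of a central arrangement equals its number of NBC sets, for every order [12, Lectures 2 and 4].

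Let $o$ and $\ell$ be the first and last elements of $E$. The NBC sets avoiding $\ell$ are exactly the NBC sets of $E\setminus\{\ell\}$. By the deletion–restriction formula, $R_n$ is therefore the number of NBC sets containing $\ell$.

No broken circuit contains $o$. So adding $o$ is a bijection from the NBC sets avoiding $o$ to those containing it. In particular, every NBC set of size $n+1$ contains $o$. Hence
$$T_n=2\,\#\{\text{NBC $n$-sets}\}+O\Bigl(\tbinom N{n-1}\Bigr),\qquad R_n=2\,\#\{\text{NBC $n$-sets containing }\ell\}+O\Bigl(\tbinom N{n-2}\Bigr).$$

We average these identities over the order, a device also used in [5]. Let $X_1,\dots,X_n$ be independent and uniform in $E$, and consider two models.

- In model 0, the order is uniformly random and independent of the $X_i$.
- In model 1, $X_n$ is placed last, and the other elements of $E$ are ordered uniformly at random, independently of $X_1,\dots,X_{n-1}$.

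Let $\phi_0$ and $\phi_1$ be the respective probabilities that the $X_i$ are distinct and form an NBC set. Then
$$T_n=\frac{2N^n}{n!}\bigl(\phi_0+O(n/N)\bigr),\qquad R_n=\frac{2N^{n-1}}{(n-1)!}\bigl(\phi_1+O(n/N)\bigr). \tag{12}$$
By (1),
$$\bar\sigma_n=2n\,\frac{\phi_1+O(n/N)}{\phi_0+O(n/N)}. \tag{13}$$

### Proof of part (a)

The events in Lemma 7 are invariant under changing the signs of the vectors. So the lemma applies with $r=n$ and $d=n+1$. Write $\theta=(3/4)^n$. For each triple $I$, we have $\mathbb P(\mathcal C_I)=3\theta+O(1/N)$.

On $\mathcal C_I$, let $Y_I$ be the fourth point of $E$ in the span of $(X_i)_{i\in I}$. Let $\mathcal F_I\subseteq\mathcal C_I$ be the event that $Y_I$ precedes those three vectors. Outside an event of probability $O(n^5(5/8)^n)$, the $X_i$ fail to form an NBC $n$-set exactly when some $\mathcal F_I$ occurs. By Lemma 7(iv), the failure probability in either model is
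$$\sum_{|I|=3}\mathbb P(\mathcal F_I)+O(n^5(5/8)^n).$$

In model 0, the point $Y_I$ comes first among the four points with probability $1/4$. In model 1, this probability is $1/3$ if $n\in I$. If $n\notin I$, it is $1/4$ unless $X_n$ is one of the four points, an event of probability at most $4/N$. Therefore
$$\phi_0=1-\frac34\binom n3\theta+O(n^5(5/8)^n),$$
$$\phi_1=1-\left(\frac34\binom n3+\frac14\binom{n-1}2\right)\theta+O(n^5(5/8)^n).$$

Replacing $N^n/n!$ and $N^{n-1}/(n-1)!$ in (12) by the binomial coefficients in (3) and (4) costs a relative error $O(n^2/N)$. This proves (3) and (4). Since $n^6\theta^2=O((5/8)^n)$, formula (13) gives
$$\bar\sigma_n=2n\left(1-\frac14\binom{n-1}2\theta+O(n^5(5/8)^n)\right),$$
which is (2). $\square$

### Proof of part (b)

Call $c\in\mathbb Q^n$ a *form* if $\sum c_i=1$, its support has size between 3 and 7, and its nonzero part satisfies (11). The number of forms with a given support is bounded by an absolute constant.

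Let $\mathcal G_c$ be the event that $Y_c=\sum c_iX_i$ lies in $E$ and precedes every $X_i$ with $c_i\ne0$. By Lemma 7(i) and (iii), the failure probability in either model is $\mathbb P(\bigcup_c\mathcal G_c)$, up to an error of at most $2^{-n+o(n)}$.

Let $S_j$ be the sum of $\mathbb P(\bigcap_{c\in\mathcal K}\mathcal G_c)$ over all sets $\mathcal K$ of $j$ forms. For every fixed $k$, the Bonferroni inequalities give
$$\mathbb P\Bigl(\bigcup_c\mathcal G_c\Bigr)=\sum_{1\le j<k}(-1)^{j-1}S_j+O(S_k). \tag{14}$$

*The terms $S_j$.* For a set $\mathcal K$ of $j$ forms and a uniform sign vector $\xi$, put
$$\lambda_{\mathcal K}=\mathbb P\bigl(\langle c,\xi\rangle=\pm1\text{ for all }c\in\mathcal K\bigr)\le3/4.$$
All the $Y_c$ with $c\in\mathcal K$ lie in $E$ with probability $\lambda_{\mathcal K}^n$.

The at most $7j$ vectors $X_i$ involved, together with $X_n$, are linearly independent except with probability $O_j(1/N)$. When they are independent, these vectors and the $Y_c$ are all distinct. The ordering conditions then hold with a rational probability $\omega_{\mathcal K}$ that depends only on $\mathcal K$ and the model. Thus
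$$\mathbb P\Bigl(\bigcap_{c\in\mathcal K}\mathcal G_c\Bigr)=\omega_{\mathcal K}\lambda_{\mathcal K}^n+O_j(1/N).$$

Up to permutations of $[n-1]$, there are boundedly many types of $\mathcal K$. The numbers $\omega_{\mathcal K}$ and $\lambda_{\mathcal K}$ depend only on the type, and the number of sets of each type is a rational polynomial in $n$. Up to an error $O_j(n^{7j}/N)$, the sum $S_j$ is therefore a finite sum of terms $P(n)\lambda_0^n$, with $P$ a rational polynomial and $\lambda_0\le3/4$ rational.

*The remainder $S_k$.* Choose $l$ with $1/2+(3/4)^l<\lambda$. Apply the Erdős–Rado sunflower lemma and the pigeonhole principle. If $k$ is large enough, every set $\mathcal K$ of $k$ forms contains $l$ forms with two properties:

- their supports consist of a common core and pairwise disjoint nonempty petals;
- they agree on the core.

If the core is empty, then $\lambda_{\mathcal K}\le(3/4)^l$.

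Otherwise, the common contribution $b$ of the core to $\langle c,\xi\rangle$ vanishes with probability at most $1/2$. Condition on a value $b\ne0$. The contribution $Z$ of a petal is symmetric, and it is nonzero with probability at least $1/2$. For $Z\ne0$ we have $(b+Z)^2\ne(b-Z)^2$. Hence $\mathbb P(b+Z=\pm1)\le3/4$, independently for the $l$ petals.

In both cases $\lambda_{\mathcal K}\le1/2+(3/4)^l$. There are $O(n^{7k})$ sets $\mathcal K$, so $S_k=O(\lambda^n)$.

*Conclusion.* By (14), we have $\phi_i=1-U_i+O(\lambda^n)$ for $i=0,1$, where each $U_i$ is a finite sum of terms $P(n)\lambda_0^n$ as above. Since $(3/4)^3<1/2$, formula (13) gives
$$\bar\sigma_n=2n(1-U_1)(1+U_0+U_0^2)+O(n\lambda^n).$$
Running the argument with a slightly smaller $\lambda>1/2$ removes the factor $n$ from the error. Expanding the product and absorbing the terms with base at most $1/2$ proves (b). $\square$

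## References

1. M. Anthony, *Chamber geometry and specification numbers of Boolean threshold functions*, arXiv:2606.29477 (2026).
2. P. Erdős, *On a lemma of Littlewood and Offord*, Bull. Amer. Math. Soc. 51 (1945).
3. K. Fukuda, A. Tamura and T. Tokuyama, *A theorem on the average number of subfaces in arrangements and oriented matroids*, Geom. Dedicata 47 (1993).
4. X. Hu, Z. Song and X. Wu, *Sharp singularity asymptotics for discrete random matrices*, arXiv:2609.39463 (2026).
5. A. A. Irmatov, *Singularity of $\{\pm1\}$-matrices and asymptotics of the number of threshold functions*, arXiv:2004.03400.
6. V. Jain, A. Sah and M. Sawhney, *Rank deficiency of random matrices*, Electron. Commun. Probab. 27 (2022). Numbering as in arXiv:2103.02467.
7. J. Kahn, J. Komlós and E. Szemerédi, *On the probability that a random $\pm1$-matrix is singular*, J. Amer. Math. Soc. 8 (1995).
8. H. H. Nguyen and M. M. Wood, *Random integral matrices: universality of surjectivity and the cokernel*, Invent. Math. 228 (2022).
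9. A. M. Odlyzko, *On subspaces spanned by random selections of $\pm1$ vectors*, J. Combin. Theory Ser. A 47 (1988).
10. O. Regev and N. Stephens-Davidowitz, *A reverse Minkowski theorem*, Ann. of Math. 199 (2024); arXiv:1611.05979.
11. M. Rudelson and R. Vershynin, *Hanson–Wright inequality and sub-gaussian concentration*, Electron. Commun. Probab. 18 (2013).
12. R. P. Stanley, *An introduction to hyperplane arrangements*, in Geometric Combinatorics, IAS/Park City Math. Ser. 13 (2007).
13. T. Tao and V. Vu, *On the singularity probability of random Bernoulli matrices*, J. Amer. Math. Soc. 20 (2007).
14. K. Tikhomirov, *Singularity of random Bernoulli matrices*, Ann. of Math. 191 (2020); arXiv:1812.09016.
15. X. Xie, *Boolean threshold functions, neuron capacity, and memory retrieval*, arXiv:2609.29756 (2026).
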